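# Injectivity of the light ray transform on generic and on analytic spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for a generic smooth Lorentzian metric in dimension at least four, the light ray transform of a symmetric tensor of any rank, known only near one light ray, determines the tensor near that ray up to the natural gauge. No symmetry, convexity, non-trapping, conjugate point or support condition is imposed. We also prove injectivity, up to gauge, on compactly supported tensors for every real-analytic globally hyperbolic spacetime with non-compact Cauchy surfaces, such as the exterior of a Kerr black hole.

## 1. Introduction

We study the kernel of the light ray transform on spacetimes without symmetries. Let $M$ be a smooth $(n+1)$-dimensional manifold with boundary, not necessarily compact, and let $g$ be a Lorentzian metric on $M$. A *light ray* is a null geodesic $\gamma:[a,b]\to M$ that meets $\partial M$ exactly at its endpoints and is transversal to $\partial M$ there. The light ray transform of a symmetric $m$-tensor $\alpha$ is
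$$
(\mathcal L_m\alpha)(\gamma)=\int_a^b\alpha_{\gamma(s)}(\dot\gamma(s),\dots,\dot\gamma(s))\,ds .
$$
It annihilates the tensors
$$
\alpha=d^s\beta+\lambda g,\qquad \beta|_{\partial M}=0. \tag{1.1}
$$
Here $\beta$ and $\lambda$ are smooth symmetric tensors of ranks $m-1$ and $m-2$, tensors of negative rank are zero, and $d^s$ is the symmetrized covariant derivative. The basic question is whether it annihilates anything else.

The known uniqueness theorems rely on symmetry or on analyticity. The Minkowski case goes back to [Ste89]. For static and stationary metrics, the problem has been reduced to a ray transform on a time slice [FIKO21, FIO21, OPS25]. In particular, Oksanen, Paternain and Sarkkinen [OPS25] treat compactly supported tensors of every rank, provided the associated magnetic flow has a finite degree property. For analytic metrics, there are results for functions under a foliation condition [Ste17, MST23], and for stationary metrics without null cut points [FIO21].

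In Riemannian geometry one passes from analytic to generic metrics by a Fredholm argument [SU05]. That argument is not available here, because the light ray transform does not see timelike singularities and is severely unstable [LOSU20, BMO26]. Nevertheless, we prove that generic metrics have a uniqueness property that is stronger than what holds in Minkowski space.

We give the set of smooth Lorentzian metrics on $M$ the Whitney $C^\infty$ topology. It is a Baire space [Hir76, Ch. 2], so residual subsets are dense.

**Theorem 1.1.** *Let $\dim M\ge4$. There is a residual set of smooth Lorentzian metrics on $M$ with the following property. Let $m\ge0$, let $\alpha$ be any smooth symmetric $m$-tensor, and let $\gamma$ be any light ray without self-intersections. Then $\mathcal L_m\alpha$ vanishes on all light rays near $\gamma$ if and only if $\alpha$ has the form (1.1) in a neighborhood of $\gamma$.*

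Thus a function whose transform vanishes near one light ray is zero along that whole ray. The same metrics satisfy a global statement.

**Corollary 1.2.** *Let $g$ belong to this residual set, and suppose that every null geodesic through an interior point extends to a light ray. Then, for every $m\ge0$, the kernel of $\mathcal L_m$ on smooth tensors consists exactly of the tensors (1.1).*

The corollary covers non-trapping spacetimes with strictly null-convex timelike boundary, with no condition on $\alpha$ at large times. It also covers slabs $[0,1]\times S$ with $S$ closed and $dt$ timelike. Some metrics must be excluded: on a flat slab, every function $f(t)$ with mean zero is in the kernel.

Theorem 1.1 does not decide whether a given metric is exceptional. Our second theorem applies to explicit spacetimes. In it $M$ is connected and has no boundary, and $\mathcal L_m$ integrates over inextendible null geodesics.

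**Theorem 1.3.** *Let $(M,g)$ be a real-analytic globally hyperbolic spacetime of dimension at least three with non-compact Cauchy surfaces. If $\alpha$ is a smooth compactly supported symmetric $m$-tensor and $\mathcal L_m\alpha=0$, then $\alpha=d^s\beta+\lambda g$ with $\beta$ and $\lambda$ smooth and compactly supported.*

**Corollary 1.4.** *In every dimension at least three, the conclusion of Theorem 1.3 holds for a residual subset of the smooth globally hyperbolic metrics with non-compact Cauchy surfaces.*

Stefanov [Ste17] asked whether his convex foliation could be replaced by the absence of conjugate points. For injectivity in the setting of Theorem 1.3, neither is needed. The theorem applies to the Kerr exterior, despite its trapped null geodesics and its ergoregion. It also applies to analytic stationary metrics $-(dt+\omega)^2+g_0$ with $g_0$ complete and non-compact and $\sup|\omega|_{g_0}<1$, without any hypothesis on the magnetic flow.

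We do not claim that the residual sets are open, and we prove no stability estimate. Our proof of the local statement does not work in dimension three.

Theorem 1.1 rests on the fact that the transform is overdetermined when $n\ge3$. This produces oscillatory functions on the space of rays that are orthogonal to the range up to any power of the frequency. They replace John's range conditions [Joh38]. We add a small oscillation of the same frequency to the metric. If an element of the kernel survives this perturbation, then pairing with these functions gives a differential equation, in the direction variable, for its partial integrals. These equations force the partial integrals to be polynomials. The use of Baire's theorem is in the spirit of generic non-solvability results for overdetermined systems [JT83].

Theorem 1.3 combines microlocal analytic continuation, as in [BQ87, Ste17], with a causal argument related to Penrose's singularity theorem.

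### 1.1. Applications

**1.1.1. Cosmology.** The linearized redshift of the cosmic microwave background is the light ray transform of a two-tensor built from the metric perturbation [LOSU18]. Only the rays that reach a small set of observers can be measured. On a flat Friedmann background one can recover spacelike singularities [LOSU18], and with more data one can recover perturbations that solve a wave equation [VW21].

Apply Theorem 1.1 to the slab between the surface of last scattering and the present. For a generic background, any open set of observers, looking at any open patch of the sky, determines the tensor up to gauge along the full length of the observed rays. Genericity is understood among all metrics, with no field equation imposed.

**1.1.2. Boundary measurements.** Under suitable hypotheses, Cauchy data for a wave operator determine the light ray transforms of its lower order coefficients [OSSU24]. The transform $\mathcal L_2$ is the linearization of null scattering data [Ste24]. Our results solve the resulting problems of integral geometry for generic metrics.

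Section 2 sets up the transport equation. Section 3 constructs the oscillatory test functions, and Section 4 proves Theorem 1.1 and Corollary 1.2. Analytic spacetimes are treated in Section 5. Two elementary lemmas are proved in the appendices.

## 2. Null geodesics and the transport equation

We write $\langle\cdot,\cdot\rangle$ for $g$ and for its dual, and $\pi:T^*M\to M$ for the projection. Let
$$
H(x,\eta)=\tfrac12\langle\eta,\eta\rangle,\qquad X=\{H,\cdot\},\qquad \{a,b\}=\partial_\eta a\cdot\partial_xb-\partial_xa\cdot\partial_\eta b .
$$
The flow $\varphi_s$ of $X$ preserves the null cone bundle $N=H^{-1}(0)\setminus0$ and the smooth measure $d\nu=\delta(H)\,dx\,d\eta$ on it. The lift of a null geodesic $\gamma$ to $N$ is denoted by $\Gamma$.

Let $\mathcal P_m$ be the bundle whose fiber at $x$ consists of the homogeneous polynomials of degree $m$ on $T_x^*M$. Raising indices identifies symmetric $m$-tensors with sections of $\mathcal P_m$. Then $d^s\beta$ becomes $X\beta$, and $\lambda g$ becomes $2H\lambda$. When the metric varies, we regard $\alpha$ as a section of the fixed bundle $\mathcal P_m$.

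We often use the following consequence of the irreducibility of quadrics.

**(F)** On a Lorentzian vector space of dimension at least three, a homogeneous polynomial that vanishes on a nonempty open subset of the null cone is divisible by the quadratic form. In dimension two, this holds if it vanishes on the whole cone.

### 2.1. The local degree property

Let $\gamma$ be a light ray. By transversality, the orbit of every $z\in T^*M$ near $\Gamma$, null or not, reaches the boundary at a time $-\sigma(z)\le0$ that depends smoothly on $z$. Set
$$
u(z)=u_{g,\alpha}(z)=\int_{-\sigma(z)}^0\alpha(\varphi_sz)\,ds,\qquad\text{so that}\qquad Xu=\alpha. \tag{2.1}
$$
The function $u$ is positively homogeneous of degree $m-1$. It vanishes at the initial point of $\Gamma$ and equals $\mathcal L_m\alpha(\gamma)$ at the final point. On a fixed compact neighborhood of $\Gamma$, the map $(g,\alpha)\mapsto u_{g,\alpha}$ is continuous from $C^{k+2}\times C^k$ to $C^k$, for metrics near the given one.

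The next definition is a local spacetime version of the degree $m$ property of [OPS25].

**Definition 2.1.** The metric $g$ has the *local degree property* if the following holds for all $m\ge0$ and all smooth $\alpha$. Whenever $\mathcal L_m\alpha=0$ near a light ray $\gamma$, each point of $\Gamma$ has a neighborhood in $N$ on which $u$ agrees with a smooth section of $\mathcal P_{m-1}$.

We detect polynomials by a scalar test. Given an orthonormal basis $e=(e_0,\dots,e_n)$ of $T_x^*M$ with $e_0$ timelike, put
$$
\eta_e(p)=(e_0+e_n)+2\sum_{a=1}^{n-1}p_ae_a+|p|^2(e_0-e_n),\qquad \ell_e(\eta)=\tfrac12\langle e_n-e_0,\eta\rangle ,
$$
where $p\in\mathbb R^{n-1}$. Then $\eta_e(p)\in N_x$ and $\ell_e(\eta_e(p))=1$. For $n\ge3$ define
$$
\mathcal Du(e)=\partial_{p_1}\partial_{p_2}^{2m+1}\,u(x,\eta_e(p))\big|_{p=0}. \tag{2.2}
$$

**Lemma 2.1.** *Let $n\ge3$, and let $u$ be smooth and positively homogeneous of degree $m-1$ on an open conic set $V\subset N_x$. If $\mathcal Du(e)=0$ whenever $\eta_e(0)\in V$, then $u$ is locally the restriction of a homogeneous polynomial of degree $m-1$. For $m=0$ this means $u=0$.*

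The proof is in Appendix A.

### 2.2. Conjugate points

Along a null geodesic $\gamma$, the bundle $Q=\dot\gamma^\perp/\mathbb R\dot\gamma$ has rank $n-1$ and a positive definite metric. The Jacobi equation descends to $Q$.

Let $\xi$ be a spacelike covector at $\gamma(0)$ with $\xi(\dot\gamma(0))=0$. Let $J_\xi$ be the solution in $Q$ with $J_\xi(0)=0$ and $\dot J_\xi(0)=\xi^\sharp$. It is not identically zero, so its zeros are isolated. If $J_\xi(s)=0$ and $s\ne0$, then $\gamma(s)$ is conjugate to $\gamma(0)$.

**Lemma 2.2.** *Transport the covector $\pi^*\xi\in T^*_{\Gamma(0)}N$ to $\Gamma(s)$ by the flow. The result annihilates the tangent space of the fiber $N_{\gamma(s)}$ if and only if $J_\xi(s)=0$.*

*Proof.* Tangent vectors to that fiber correspond to Jacobi fields $Y$ with $Y(s)=0$ and $\dot Y(s)\perp\dot\gamma(s)$. Such fields are everywhere orthogonal to $\dot\gamma$. The transported covector takes the value $\xi(Y(0))$ on $Y$. Since the Wronskian is constant, this equals $-\langle J_\xi(s),\dot Y(s)\rangle$. ∎

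Conjugate points cannot in general be removed by a small perturbation. When $n\ge3$, the zeros of one Jacobi field can.

**Lemma 2.3.** *Let $n\ge3$, let $\gamma$ be a light ray with $\gamma(0)$ in the interior, and let $\xi$ be as above. There are arbitrarily small smooth perturbations of $g$, compactly supported in the interior and away from $\gamma(0)$, for which $\gamma$ is still a light ray and*
$$
J_\xi(s)\ne0\quad\text{for all }s\ne0. \tag{2.3}
$$

The proof is in Appendix B.

## 3. An approximate cokernel

In this section $n\ge3$ and $g$ is fixed. Let $\gamma$ be a light ray with $\Gamma(0)=z_0=(x_0,\eta_0)$ and $x_0$ in the interior. Let $\xi$ be a spacelike covector at $x_0$, orthogonal to $\eta_0$, that satisfies (2.3).

Choose a smooth real function $\phi$ on $M$ with $d\phi(x_0)=\xi$ and $\operatorname{Hess}\phi(\dot\gamma(0),\dot\gamma(0))>0$. We regard $\phi$ also as a function on $T^*M$. Then $X\phi=\langle d\phi,\eta\rangle$ and $X^2\phi(z_0)>0$.

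Let $\Sigma$ be a small neighborhood of $z_0$ in the hypersurface $\{X\phi=0\}\subset N$. It is transversal to $X$, so the lifted light rays through $\Sigma$ form a flow box $\mathcal T\subset N$ around $\Gamma$. We extend functions on $\Sigma$ to $\mathcal T$ by making them constant along the flow. Let $\Phi$ be the extension of $\phi|_\Sigma$.

By Taylor's formula along the flow, near $z_0$ we have
$$
\phi-\Phi=\tau^2, \tag{3.1}
$$
where $\tau$ is a smooth defining function of $\Sigma$. The vertical vector $\xi$ is tangent to $N_{x_0}$ at $\eta_0$, and the derivative of $X\phi$ in this direction is $\langle\xi,\xi\rangle\ne0$. Hence $(x,\tau)$ can be completed to coordinates $(x,\omega,\tau)$ on $N$, with $\omega\in\mathbb R^{n-1}$. Write $d\nu=\varrho\,dx\,d\omega\,d\tau$.

We shrink $\Sigma$ to a product $U\times\Omega$ in the coordinates $(x,\omega)$, so small that $d\phi\neq0$ on $U$ and
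$$
\text{the restrictions of $\Phi$ to the fibers of $N$ have no critical points in }\mathcal T\setminus\Sigma. \tag{3.2}
$$
Near $z_0$, property (3.2) follows from (3.1). Near the rest of $\Gamma$ it follows from (2.3), Lemma 2.2 and compactness.

For $b\in C_0^\infty(\Sigma)$, define a section $Tb$ of the dual bundle $\mathcal P_m^*$ over $U$ by
$$
(Tb)_x(P)=\int_\Omega (P\,b\,\varrho)(x,\omega,0)\,d\omega .
$$
The hyperplane $d\phi(x)^\perp$ is Lorentzian of dimension $n\ge3$. By (F), the polynomials that vanish on the fibers of $\Sigma$ therefore form the subbundle
$$
I=H\,\mathcal P_{m-2}+(X\phi)\,\mathcal P_{m-1}.
$$
Let $I^\perp\subset\mathcal P_m^*$ be its annihilator.

**Lemma 3.1.** *(a) $T$ maps $C_0^\infty(\Sigma)$ onto $C_0^\infty(U;I^\perp)$.*

*(b) Suppose $G\in C(\Sigma)$ satisfies $\int_\Sigma Gb\varrho\,dx\,d\omega=0$ for all $b\in\ker T$. Then $G$ agrees on each fiber of $\Sigma$ with an element of $\mathcal P_m$.*

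*Proof.* Fix a nonzero $\kappa\in C_0^\infty(\Omega)$ with $\kappa\ge0$. The form $\int PP'\kappa\varrho\,d\omega$ is a smooth positive definite metric on $\mathcal P_m/I$. Hence $P\mapsto T(\kappa P)$ is a bundle isomorphism $\mathcal P_m/I\to I^\perp$. This proves (a).

For (b), let $P_G$ be the fiberwise orthogonal projection of $G$ onto the polynomials in $L^2(\kappa\varrho\,d\omega)$. By the proof of (a), every $b\in C_0^\infty(\Sigma)$ has the form $b_0+\kappa P$ with $Tb_0=0$. Both terms integrate to zero against $(G-P_G)\varrho$. Thus $G=P_G$. ∎

**Lemma 3.2.** *Let $b_0\in\ker T$ and $l\ge1$. There are $b_1,\dots,b_{l-1}\in C_0^\infty(\Sigma)$ such that the flow invariant functions*
$$
w_\mu=e^{i\mu\Phi}\sum_{j<l}\mu^{-j}b_j
$$
*satisfy $\left|\int_N\alpha\,w_\mu\,d\nu\right|\le C\mu^{-l}\|\alpha\|_{C^0}$ for all $\mu\ge1$ and all continuous sections $\alpha$ of $\mathcal P_m$. The norm is taken over a fixed compact set.*

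*Proof.* Let $b\in C_0^\infty(\Sigma)$. We integrate $\alpha be^{i\mu\Phi}$ first over the fibers of $N$, on which the coefficients of $\alpha$ are constant. By (3.2), the part away from $\Sigma$ is $O(\mu^{-\infty})\|\alpha\|_{C^0}$. Near $\Sigma$ we use (3.1) and stationary phase in $\tau$. With $c=\sqrt\pi\,e^{-i\pi/4}$, this gives for every $r$
$$
\int_N\alpha be^{i\mu\Phi}d\nu=c\mu^{-1/2}\Big(\sum_{j<r}\mu^{-j}\int_Ue^{i\mu\phi}\,(T_jb)(\alpha)\,dx+O(\mu^{-r})\|\alpha\|_{C^0}\Big).
$$
Here $T_0=T$, and each $T_jb$ is a smooth section of $\mathcal P_m^*$ supported in the projection to $U$ of $\operatorname{supp}(b|_\Sigma)$.

We show by induction on $l$ that the $b_j$ can be chosen so that
$$
\int_N\alpha w_\mu\,d\nu=c\mu^{-l-1/2}\Big(\int_Ue^{i\mu\phi}\,S_l(\alpha)\,dx+O(\mu^{-1})\|\alpha\|_{C^0}\Big) \tag{3.3}
$$
for some $S_l\in C_0^\infty(U;\mathcal P_m^*)$. For $l=1$ this holds because $Tb_0=0$.

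Assume (3.3). Let $\lambda$ and $\beta$ be smooth sections of $\mathcal P_{m-2}$ and $\mathcal P_{m-1}$, compactly supported in $U$. The left side of (3.3) vanishes for $\alpha=e^{-i\mu\phi}H\lambda$, since $H=0$ on $N$. Because $w_\mu\,d\nu$ is invariant, it also vanishes for
$$
\alpha=\mu^{-1}X(e^{-i\mu\phi}\beta)=e^{-i\mu\phi}\big(-i(X\phi)\beta+\mu^{-1}X\beta\big).
$$
Both families are bounded in $C^0$. Letting $\mu\to\infty$ shows that $S_l$ annihilates $I$. By Lemma 3.1(a) there is $b_l$ with $Tb_l=-S_l$, and this gives (3.3) for $l+1$. ∎

## 4. Main theorem

**Theorem 4.1.** *If $n\ge3$, the metrics with the local degree property form a residual set.*

*Proof.* **Step 1. The exceptional sets.** Fix an auxiliary Riemannian metric to define norms, a distance on $T^*M$, and an exhaustion of $M$ by compact sets $K_j$. Given $m$, put $k=2m+4$. Let $\mathcal A_j$ be the $C^k$ closure of the set of smooth sections of $\mathcal P_m$ that are supported in $K_j$ and have $C^{k+1}$ norm at most one. This set is compact in $C^k$.

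Fix a countable dense set of bases $f=(f_0,\dots,f_n)$ of cotangent spaces $T_x^*M$ at interior points. If $f_0$ is timelike for $g$, the Gram–Schmidt process gives an orthonormal basis $e(g)$ that depends continuously on $g_x$. Put $z(g)=(x,\eta_{e(g)}(0))$. Let $\mathcal O_f$ be the open set of metrics for which $f_0$ is timelike and $z(g)$ lies on a lifted light ray.

Let $F=F_{f,m,j}$ be the set of $g\in\mathcal O_f$ for which there is $\alpha\in\mathcal A_j$ such that

1. $\mathcal L_m\alpha=0$ on every light ray of $g$ whose lift passes at distance less than $1/j$ from $z(g)$;
2. $|\mathcal Du_{g,\alpha}(e(g))|\ge1/j$.

Light rays persist under perturbation, so the failure of condition 1 is an open condition on $(g,\alpha)$. Condition 2 is closed. Since $\mathcal A_j$ is compact, $F$ is closed in $\mathcal O_f$. In Steps 2 and 3 we show that $F$ has empty interior, and hence is nowhere dense.

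**Step 2. An oscillating perturbation.** Suppose that $g$ is an interior point of $F$. Write $e=e(g)$, $z_0=z(g)=(x_0,\eta_0)$ and $\xi=e_1$. By Lemma 2.3 we may assume (2.3), without changing $e$ or $z_0$. We use the objects of Section 3 for this metric, with $\Sigma$ contained in the ball of radius $1/(2j)$ about $z_0$.

Choose a smooth section $h$ of $\mathcal P_2$, compactly supported in the interior, that equals $\ell_e^2$ at $x_0$. Define metrics $g_\mu$ by their Hamiltonians
$$
H_\mu=H+\mu^{-l}\,h\cos(\mu\phi).
$$
The perturbations have fixed compact support and tend to zero in $C^{l-1}$. We can therefore fix $l\ge k+3$ so large that $g_\mu\in F$ for all large $\mu$.

Let $\alpha_\mu\in\mathcal A_j$ satisfy conditions 1 and 2 for $g_\mu$, and put $u_\mu=u_{g_\mu,\alpha_\mu}$. Along a sequence $\mu\to\infty$ we have $\alpha_\mu\to\alpha$ in $C^k$. Hence $u_\mu\to u=u_{g,\alpha}$ in $C^k$ on a neighborhood of $\Gamma$ in $T^*M$, which we may assume contains $\mathcal T$. In particular,
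$$
|\mathcal Du(e)|\ge1/j. \tag{4.1}
$$

The metrics $g_\mu$ and $g$ agree near $\partial M$. For large $\mu$, the final point of any orbit in $\mathcal T$ is therefore also the final point of a lifted light ray of $g_\mu$ covered by condition 1. So $u_\mu$ vanishes at both ends of every orbit of $X$ in $\mathcal T$.

Take $b_0\in\ker T$, and let $w_\mu$ be given by Lemma 3.2. Integration along the flow gives $\int_N(Xu_\mu)w_\mu\,d\nu=0$. Equation (2.1) for $g_\mu$ holds on an open subset of $T^*M$, and reads
$$
Xu_\mu+\mu^{-l}\{h\cos(\mu\phi),u_\mu\}=\alpha_\mu .
$$
It follows that
$$
\int_N\{h\cos(\mu\phi),u_\mu\}\,w_\mu\,d\nu=\mu^l\int_N\alpha_\mu w_\mu\,d\nu=O(1). \tag{4.2}
$$

**Step 3. Passing to the limit.** Let $V=d\phi\cdot\partial_\eta$. Then
$$
\{h\cos(\mu\phi),u_\mu\}=\mu\sin(\mu\phi)\,hVu_\mu+\cos(\mu\phi)\{h,u_\mu\}.
$$
Dividing (4.2) by $\mu$, we obtain
$$
\int_N\big(e^{i\mu(\Phi+\phi)}-e^{i\mu(\Phi-\phi)}\big)\,b_0\,hVu_\mu\,d\nu=O(\mu^{-1}).
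$$
The amplitudes are bounded in $C^3$ and supported in a fixed compact set over the interior of $M$. By (3.2), neither phase has a critical point outside $\Sigma$.

On $\Sigma$ we have $d(\Phi+\phi)=2\,d\phi\ne0$, so the first exponential contributes $O(\mu^{-1})$. By (3.1) and stationary phase in $\tau$, the integral with the second exponential equals
$$
c\mu^{-1/2}\int_\Sigma b_0\,(hVu_\mu)\,\varrho\,dx\,d\omega+O(\mu^{-1}).
$$
Hence $\int_\Sigma b_0(hVu)\varrho\,dx\,d\omega=0$. The limit $u$ does not depend on $b_0$, so Lemma 3.1(b) applies. It gives a homogeneous polynomial $P$ of degree $m$ such that $hVu=P$ on $N_{x_0}\cap e_1^\perp$ near $\eta_0$.

When $p_1=0$, we have $\eta_e(p)\perp e_1$, $\partial_{p_1}\eta_e(p)=2e_1$ and $h(x_0,\eta_e(p))=1$. Thus
$$
\partial_{p_1}u(x_0,\eta_e(p))=2P(\eta_e(p))\qquad\text{for small $p$ with }p_1=0 .
$$
The right side has degree at most $2m$ in $p_2$. So $\mathcal Du(e)=0$, which contradicts (4.1).

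**Step 4. Conclusion.** Let $g$ lie outside the countable union of the sets $F_{f,m,j}$. Let $\alpha$ be smooth, with $\mathcal L_m\alpha=0$ on an open set $\mathcal U$ of light rays.

Suppose that $f$ is one of our bases and that $z(g)$ lies on the lift of a ray in $\mathcal U$. Multiply $\alpha$ by a cutoff equal to one near that ray, and by a small constant. For all large $j$, the result belongs to $\mathcal A_j$ and satisfies condition 1. Condition 2 must then fail for all large $j$, so $\mathcal Du(e(g))=0$.

The bases $e(g)$ are dense among the orthonormal bases. By continuity and Lemma 2.1, $u$ is locally a polynomial of degree $m-1$ on each interior fiber of the set of lifted rays of $\mathcal U$.

Take a product neighborhood, with connected fibers, of a point of this set. By (F), on each interior fiber $u$ is the restriction of a unique trace-free element of $\mathcal P_{m-1}$. By continuity the same holds over $\partial M$. The coefficients are determined by interpolation at finitely many points of the fiber, so they depend smoothly on $x$. ∎

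*Proof of Theorem 1.1.* Let $g$ have the local degree property, and let $\mathcal L_m\alpha=0$ near $\gamma$. The trace-free sections that represent $u$ near the points of $\Gamma$ are unique by (F). Since $\gamma$ is embedded, they patch to a smooth section $\beta$ on a neighborhood of $\gamma$.

We have $\beta|_{\partial M}=0$, because $u$ vanishes at both ends of the nearby rays. The polynomial $\alpha-X\beta$ vanishes on an open subset of each null cone, so it is divisible by $H$. This is (1.1). The converse follows by integrating along the rays. ∎

*Proof of Corollary 1.2.* Let $\mathcal L_m\alpha=0$. At an interior point $x$, the function $u(x,\cdot)$ is defined and locally polynomial on all of $N_x$. It is therefore polynomial on each of the two components of $N_x$. Reversing the rays and using $\mathcal L_m\alpha=0$ gives $u(x,-\eta)=(-1)^{m-1}u(x,\eta)$, so the two polynomials agree.

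We obtain a smooth trace-free $\beta$ on the interior. Every boundary point is an endpoint of a light ray, so $\beta$ extends smoothly to $\partial M$ and vanishes there. We conclude as in the previous proof. ∎

## 5. Analytic spacetimes

Let $(M,g)$ be as in Theorem 1.3, so that $n\ge2$. For the sake of Corollary 1.4, we allow $\alpha$ to be merely continuous.

Put $E_m=\mathcal P_m/H\mathcal P_{m-2}$, and let $D$ be the operator from sections of $E_{m-1}$ to sections of $E_m$ induced by $X$. Its symbol at $\xi$ is multiplication by $\langle\xi,\cdot\rangle$. The ring $\mathbb C[\eta]/(H)$ is an integral domain, so this symbol is injective for every nonzero complex $\xi$. In particular, if $D\beta$ is continuous, then $\beta$ is continuous by elliptic regularity.

### 5.1. Tools

We write $WF_a$ for the analytic wave front set. A distribution defines the zero microfunction at $(x_0,\xi_0)$ exactly when $(x_0,\xi_0)$ is not in its analytic wave front set. We use the rules for $WF_a$ under pullback and integration [Hör90, Thms. 8.5.1 and 8.5.4], and the following three results.

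**(A1)** [Hör90, Thm. 8.5.6]. Suppose that the restriction of a smooth real function $\psi$ to $\operatorname{supp}v$ has a local minimum at $x_0$, and that $d\psi(x_0)\ne0$. Then $(x_0,\pm d\psi(x_0))\in WF_a(v)$.

**(A2)** [SKK73, Ch. II, §2.1]. A square matrix of microdifferential operators with invertible principal symbol is invertible.

**(A3)** [SKK73, Ch. II, §3.3 and Ch. III, §1.3]. Let $f(x,\theta)$ be real and analytic near $(x_0,\theta_0)\in\mathbb R^{n+1}\times\mathbb R^n$. Suppose that $x\mapsto(f,\partial_\theta f)$ is a local diffeomorphism. For analytic $a$, put
$$
R_av(\theta,r)=\int\delta(r-f(x,\theta))\,a(x,\theta)\,v(x)\,dx .
$$
Then $R_a$ maps germs of microfunctions at $(x_0,d_xf)$ to germs at $(\theta_0,f;\,dr-\partial_\theta f\,d\theta)$. The map $R_1$ is bijective. Moreover $R_a=R_1A$, where $A$ is a microdifferential operator of order zero whose principal symbol at $(x_0,d_xf)$ is $a(x_0,\theta_0)$.

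The first lemma provides a substitute for the Saint-Venant operator.

**Lemma 5.1.** *The distribution solutions of $D\beta=0$ form a locally constant sheaf. Each point has a neighborhood with an analytic differential operator $W$ such that a distribution germ $\alpha$, at any point of that neighborhood, has the form $D\beta$ if and only if $W\alpha=0$.*

*Proof.* For $m=0$ take $W=1$. Otherwise, complexify and trivialize the bundles. Let $\mathscr D$ be the sheaf of holomorphic differential operators. Since $\mathscr D$ is coherent, there is locally an exact sequence
$$
\mathscr D^{r_2}\xrightarrow{\ \cdot W\ }\mathscr D^{r_1}\xrightarrow{\ \cdot D\ }\mathscr D^{r_0}\longrightarrow\mathscr M\longrightarrow0 .
$$
The symbol of $D$ is injective at all nonzero complex covectors. Hence the characteristic variety of $\mathscr M$ lies in the zero section. A coherent module with this property is a flat connection, so it is locally isomorphic to $\mathscr O^d$ for some $d\ge0$ [Kas03, Ch. 4].

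Apply $\operatorname{Hom}_{\mathscr D}(\cdot,\mathcal D')$ to germs at real points, where $\mathcal D'$ denotes distributions. This gives $\ker D\cong\mathbb C^d$ and $\ker W/\operatorname{im}D\cong\operatorname{Ext}^1_{\mathscr D}(\mathscr O,\mathcal D')^d$. The last group is computed by the de Rham complex and vanishes by the Poincaré lemma. ∎

The next lemma replaces the foliation condition. It does not use analyticity. We refer to [O'N83, Chs. 10 and 14] for the causality theory in its proof.

**Lemma 5.2.** *Let $K\subset M$ be compact and nonempty. There are $x_0\in K$ and a smooth function $\psi$ near $x_0$ with the following properties.*

1. *$\psi|_K$ has a local minimum at $x_0$, and $\xi_0=d\psi(x_0)$ is spacelike.*
2. *No null geodesic through $x_0$ tangent to $\ker\xi_0$ contains a point of $K$ conjugate to $x_0$.*

*Proof.* Let $t$ be a smooth time function with timelike gradient whose level sets are Cauchy surfaces [BS05]. Let $S$ be a level set strictly to the future of $K$. The set $J^+(K)\cap S$ is compact and nonempty, while $S$ is connected and non-compact. So this set has a boundary point $q$ in $S$, and $q\in J^+(K)\setminus I^+(K)$.

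Let $p$ maximize $t$ on $K\cap J^-(q)$. Then $p$ is joined to $q$ by a null geodesic, and we let $\gamma$ be its maximal extension. No point of $K$ follows $p$ on $\gamma$. If a point $p'\in K$ preceding $p$ were conjugate to $p$, we would have $q\in I^+(p')$. Thus no point of $K$ is conjugate to $p$ along $\gamma$.

The same holds for all null initial vectors near $(p,\dot\gamma)$. Indeed, by global hyperbolicity, the parameters at which the nearby geodesics meet $K$ stay in a compact subinterval of the domain of $\gamma$. Conjugacy is a closed condition, and short geodesics have no conjugate points.

Choose $q'$ on $\gamma$ between $p$ and $q$, in a convex neighborhood of $p$. Let $c$ be a future timelike curve with $c(0)=q'$. For $x$ in a small closed ball $B$ about $p$, define $\rho(x)$ by requiring that $c(\rho(x))$ lie on the future light cone of $x$. Then $\rho$ is smooth and $d\rho$ is null. Also $\langle d\rho,dt\rangle<0$ and $\ker d\rho(p)=\dot\gamma^\perp$.

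If $x\in K\cap B$ and $\rho(x)\le0$, there is a causal curve from $x$ through $c(\rho(x))$ and $q'$ to $q$. Since $q\notin I^+(K)$, this curve is an unbroken null geodesic. Hence $\rho\ge0$ on $K\cap B$, with equality only at $p$ and at points of $\gamma$ that precede $p$.

Let $x_\varepsilon$ minimize $\psi_\varepsilon=\rho-\varepsilon t$ on $K\cap B$. Then
$$
0\le\rho(x_\varepsilon)\le\varepsilon\,\big(t(x_\varepsilon)-t(p)\big).
$$
Every limit point as $\varepsilon\downarrow0$ has $\rho=0$ and $t\ge t(p)$, so $x_\varepsilon\to p$. For small $\varepsilon>0$,
$$
\langle d\psi_\varepsilon,d\psi_\varepsilon\rangle=-2\varepsilon\langle d\rho,dt\rangle+O(\varepsilon^2)>0 .
$$
The null directions in $\ker d\psi_\varepsilon(x_\varepsilon)$ converge to $\mathbb R\dot\gamma$, which is the only null direction in $\dot\gamma^\perp$. So we may take $x_0=x_\varepsilon$ and $\psi=\psi_\varepsilon$ with $\varepsilon$ small. ∎

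### 5.2. Proofs of Theorem 1.3 and Corollary 1.4

Let $\alpha$ be a continuous compactly supported section of $E_m$ with $\mathcal L_m\alpha=0$. Let $K$ be the set of points near which $\alpha$ is not of the form $D\beta$. This set is compact, and locally it equals $\operatorname{supp}W\alpha$.

For $m=0$, the next lemma is essentially contained in [Ste17, MST23]. Its second step uses the ruled hypersurfaces of [Ste17].

**Lemma 5.3.** *If $\xi_0$ is a spacelike covector at $x_0$ with property 2 of Lemma 5.2, then $(x_0,\xi_0)\notin WF_a(W\alpha)$.*

*Proof.* Fix $\eta_0\in N_{x_0}\cap\xi_0^\perp$, and let $\gamma$ be the corresponding null geodesic.

**Step 1. Localization.** The orbit space of $X$ in $N$ is an analytic manifold. Let $\varpi$ be the projection onto it, so that $\mathcal L_m$ is integration along the fibers of $\varpi$. Say that a covector $\zeta$ on the orbit space is *attached* to $(x,\xi)\in T^*M$ if $\varpi^*\zeta=\pi^*\xi$ at a point of the orbit lying over $x$. The rules for pullback and integration give, for every continuous compactly supported $\alpha'$,
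$$
WF_a(\mathcal L_m\alpha')\subset\{\zeta:\ \zeta\text{ is attached to some }(x,\xi)\text{ with }x\in\operatorname{supp}\alpha'\}. \tag{5.1}
$$

Let $\zeta_0$ be the covector at $\Gamma$ attached to $(x_0,\xi_0)$. By Lemma 2.2, any other point to which $\zeta_0$ is attached is conjugate to $x_0$. Finitely many of these points lie in $\operatorname{supp}\alpha$, and none lies in $K$.

Near each of them, write $\alpha=D\beta$ and subtract $D(\chi'\beta)$, where $\chi'$ is a cutoff with small support. This changes neither $\mathcal L_m\alpha$ nor the germ of $\alpha$ at $x_0$. So we may assume that $\alpha$ vanishes near these points.

Let $\chi$ be a cutoff with small support, equal to one near $x_0$. Since $\mathcal L_m(\chi\alpha)=-\mathcal L_m((1-\chi)\alpha)$, the inclusion (5.1) gives
$$
\zeta_0\notin WF_a(\mathcal L_m(\chi\alpha)). \tag{5.2}
$$

**Step 2. Ruled hypersurfaces.** Take analytic coordinates centered at $x_0$ in which $\{x^0=0\}$ is spacelike. Let $y$ range over this hyperplane. Let $\theta$ range near $\xi_0$ in an affine hyperplane of covectors that does not contain $0$.

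The covectors $\xi_0$ and $\eta_0$ are independent. By the implicit function theorem, there is an analytic choice of $\eta(y,\theta)\in N_y\cap\theta^\perp$ with $\eta(0,\xi_0)=\eta_0$. Put
$$
\Psi(s,y,\theta)=\pi\varphi_s(y,\eta(y,\theta)),\qquad \iota(y,\theta)=\varpi(y,\eta(y,\theta)).
$$
For fixed $\theta$, the map $\Psi$ is a local diffeomorphism. Define $f$ by $f(\Psi(s,y,\theta),\theta)=\theta\cdot y$. Then $f=\theta\cdot x+O(|x|^2)$, so (A3) applies. For $\alpha'$ supported close to $x_0$, strong causality and a change of variables give
$$
R\alpha'(\theta,r):=\int\delta(r-\theta\cdot y)\,(\iota^*\mathcal L_m\alpha')(y,\theta)\,dy=\int\delta(r-f(x,\theta))\,a(x,\theta)\,\alpha'(x)\,dx .
$$
Here $a$ is an analytic row vector, and $a(0,\xi_0)$ is a nonzero multiple of evaluation at $\eta_0$. By (A3), $R=R_1A_{\eta_0}$ for a row $A_{\eta_0}$ of operators of order zero with this principal symbol.

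For a hyperfunction $\beta$ with small compact support we have $R(D\beta)=0$, because the integrand is a derivative in $s$. Hence $A_{\eta_0}D=0$ on germs of microfunctions at $(x_0,\xi_0)$.

We claim that $(\xi_0,0;dr)\notin WF_a(R(\chi\alpha))$. By (5.1), any $\zeta\in WF_a(\mathcal L_m(\chi\alpha))$ over $\iota(y,\theta)$ is attached to some $(x,\xi)$ with $x=\Psi(s,y,\theta)$ near $x_0$. Then $\iota^*\zeta=\Psi^*\xi\neq0$, so the pullback rule applies to $\iota$. If the claim fails, there is such a $\zeta$ with $\theta=\xi_0$, $\theta\cdot y=0$ and
$$
\Psi^*\xi=d(\theta\cdot y)=\Psi^*(d_xf)+\partial_\theta f\,d\theta .
$$
The $(s,y)$ components give $\xi=d_xf$. The $\theta$ components then give $\partial_\theta f=0$. Since also $f=0$, we get $x=x_0$ and $\xi=\xi_0$. Thus $\zeta=\zeta_0$, contrary to (5.2).

This proves the claim. Hence $A_{\eta_0}\alpha=0$ at $(x_0,\xi_0)$.

**Step 3. Ellipticity.** By (F), an element of the fiber of $E_m$ at $x_0$ that vanishes on $N_{x_0}\cap\xi_0^\perp$ lies in the image of the symbol $\sigma(D)(x_0,\xi_0)$. Choose finitely many $\eta_0$ whose evaluations form a basis of the annihilator of this image. Stack the corresponding rows into a matrix $A$. Then $A\alpha=0$ and $AD=0$.

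Let $B$ be a constant matrix that is a left inverse of $\sigma(D)(x_0,\xi_0)$. By (A2), both $BD$ and the square matrix $\binom AB$ are invertible at $(x_0,\xi_0)$. Put $\beta=(BD)^{-1}B\alpha$. Both $A$ and $B$ annihilate $\alpha-D\beta$, so $\alpha=D\beta$ as a microfunction. Since $WD=0$, we get $W\alpha=0$ at $(x_0,\xi_0)$. ∎

*Proof of Theorem 1.3.* If $K$ were nonempty, Lemmas 5.2 and 5.3 would contradict (A1), applied to a component of $W\alpha$ whose support contains $x_0$. So $D\beta=\alpha$ is locally solvable everywhere. By Lemma 5.1, the germs of its solutions form a covering space of $M$.

Write $M=\mathbb R\times S$ using the time function, and choose $T$ with $t>T$ on $\operatorname{supp}\alpha$. Over $\{t<T\}$, the covering has the section $\beta=0$. The inclusion of this set in $M$ is a homotopy equivalence, so the section extends to a global solution $\beta$.

Integrating $X\beta=\alpha$ along future directed null geodesics and using $\mathcal L_m\alpha=0$ gives
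$$
\beta(z)=\int_{s<0}\alpha(\varphi_sz)\,ds=-\int_{s>0}\alpha(\varphi_sz)\,ds. \tag{5.3}
$$
By parity, this holds for all $z\in N$. Thus $\beta$ is supported in the compact set $J^+(\operatorname{supp}\alpha)\cap J^-(\operatorname{supp}\alpha)$, and it is smooth if $\alpha$ is. For its trace-free representative, $\alpha-d^s\beta$ is a compactly supported multiple of $g$. ∎

*Proof of Corollary 1.4.* The cones of a globally hyperbolic metric lie strictly inside those of another globally hyperbolic metric $g'$ [BM11]. The Cauchy surfaces of $g'$ are then Cauchy surfaces for all nearby metrics. So the metrics under consideration form an open set.

Let $K_j$ be a compact exhaustion of $M$. Let $\mathcal A_j$ now be the set of sections of $\mathcal P_m$ supported in $K_j$ with Lipschitz norm at most one. It is compact in $C^0$.

Define $u_{g,\alpha}$ by the first integral in (5.3). For the nearby metrics above, all causal segments with endpoints in $K_j$ lie in one compact set. Hence $u_{g,\alpha}$ and $\mathcal L_m\alpha$ depend continuously on $g$ and on $\alpha\in\mathcal A_j$.

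Let $\Delta(g,\alpha,x)$ be the distance from $u_{g,\alpha}(x,\cdot)$ to $\mathcal P_{m-1}$, in the supremum norm over null covectors of auxiliary length one. It is continuous, because the restricted polynomials form a space of constant dimension.

Consider the metrics for which $\mathcal L_m\alpha=0$ and $\Delta(g,\alpha,x)\ge1/j$ for some $(\alpha,x)\in\mathcal A_j\times K_j$. By compactness they form a closed set. By (5.3), which was proved for continuous $\alpha$, this set contains no analytic metric. Analytic metrics are dense for any compatible analytic structure on $M$ [Hir76, Ch. 2, §5], so the set is nowhere dense.

Take $g$ outside the union of these sets over $m$ and $j$. For every smooth compactly supported $\alpha$ in the kernel, $u_{g,\alpha}$ is then polynomial on each fiber. We conclude as after (5.3). ∎

## Appendix A. Proof of Lemma 2.1

Fix $e$ with $\eta_e(0)\in V$, and put $v(p)=u(\eta_e(p))$. For $p_0\in\mathbb R^{n-1}$ and an orthogonal matrix $O$, we have $\eta_e(p_0+Op)=\eta_{e'}(p)$. Here $e'$ is the orthonormal basis defined by
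$$
e_0'+e_n'=\eta_e(p_0),\qquad e_0'-e_n'=e_0-e_n,\qquad e_a'=\sum_bO_{ba}\big(e_b+p_{0,b}(e_0-e_n)\big).
$$
The hypothesis therefore gives $(A\cdot\partial_p)(B\cdot\partial_p)^{2m+1}v=0$ near $p=0$, for all orthonormal pairs $A,B\in\mathbb R^{n-1}$.

The polynomials $(A\cdot\zeta)(B\cdot\zeta)^{2m+1}$ have no common zero $\zeta\in\mathbb C^{n-1}\setminus0$. To see this, rotate the pair in a real plane on which $\zeta$ does not vanish. Both factors are then nonzero trigonometric polynomials of the angle. By the Nullstellensatz, the ideal these polynomials generate contains all monomials of some degree. Thus $v$ is a polynomial near $0$.

On the cone, $\eta=\ell_e(\eta)\,\eta_e(p)$ with $p_a=\langle e_a,\eta\rangle/(2\ell_e(\eta))$. By homogeneity, for every large $q$ we have $u=P/\ell^q$ near $\eta_e(0)$, where $\ell=\ell_e$ and $P$ is a homogeneous polynomial.

Repeat the argument with a second basis that has the same $e_0+e_n$, and whose linear form $\ell'$ is not proportional to $\ell$. This gives $u=P'/\ell'^q$. By (F), $\ell'^qP\equiv\ell^qP'$ modulo $H$.

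The form $H$ is positive definite on $\{\ell=\ell'=0\}$. So the complex variety $\{H=\ell=\ell'=0\}$ has codimension three, and $H,\ell^q,\ell'^q$ is a regular sequence. Therefore $P\in(H,\ell^q)$. It follows that $u$ is the restriction of a homogeneous polynomial of degree $m-1$. ∎

## Appendix B. Proof of Lemma 2.3

We perturb the curvature along $\gamma$, as in [KT72]. It suffices to remove the positive zeros $s_1<\dots<s_r$ of $J_\xi$ by a perturbation supported away from $\gamma(\{s\le0\})$. The negative zeros are then removed in the same way.

In a parallel orthonormal frame of $Q$, the Jacobi equation reads $\ddot J+R(s)J=0$ in $\mathbb R^{n-1}$. Let $Y(s,s')$ be the matrix solution with $Y(s',s')=0$ and $\partial_sY(s',s')=\mathrm{Id}$.

Conjugate points along a null geodesic are isolated. A light ray has finitely many double points, since otherwise it would be tangent to itself and hence closed. We can therefore choose $s_*\in(0,s_1)$ such that $\gamma(s_*)$ is not a double point and every $Y(s_i,s_*)$ is invertible.

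Near $\gamma(s_*)$, choose functions $y^1,\dots,y^{n-1}$ that vanish on $\gamma$ and whose differentials are dual to the frame of $Q$. Choose a section $h$ of $\mathcal P_2$, supported near $\gamma(s_*)$, such that $\kappa(s)=h(\Gamma(s))$ is nonnegative and has integral one. For a small symmetric matrix $B$, put
$$
H_B=H+\tfrac12B_{ab}\,y^ay^b\,h .
$$
The corresponding metric has the same 1-jet as $g$ along $\gamma$. So $\gamma$ remains a light ray, and the frame remains parallel. Linearizing Hamilton's equations shows that the Jacobi equation on $Q$ becomes
$$
\ddot J+(R+\kappa B)J=0 .
$$
Let $J^B$ be its solution with the initial data of $J_\xi$. The derivative of $B\mapsto J^B(s_i)$ at $B=0$ is
$$
B\longmapsto-\int\kappa(s)\,Y(s_i,s)\,B\,J_\xi(s)\,ds .
$$
If the support of $\kappa$ is small, this map is close to $B\mapsto-Y(s_i,s_*)BJ_\xi(s_*)$. The latter is onto, because $J_\xi(s_*)\ne0$.

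Hence, near each $(0,s_i)$, the set $\{(B,s):J^B(s)=0\}$ has codimension $n-1\ge2$. Its projection to the space of matrices has measure zero. For small $B$, every positive zero of $J^B$ is close to one of the $s_i$. So $J^B$ has no positive zero for almost every small $B$. ∎
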